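\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\TF}{TF}
\DeclareMathOperator{\ch}{ch}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fl}{\overline{\mathbb F}_\ell}
\newcommand{\Zl}{\overline{\mathbb Z}_\ell}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\bR}{\mathbf R}
\newcommand{\one}{\mathbf 1}
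\newcommand{\V}{\mathbb V}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\ff}{\mathfrak f}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fH}{\mathfrak H}
\newcommand{\sG}{\mathsf G}
\newcommand{\sT}{\mathsf T}
\newcommand{\sU}{\mathsf U}
\newcommand{\Waff}{W_{\mathrm{aff}}}

\title{On the reduction of $\ell$-blocks of $p$-adic groups\\ to unipotent blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a connected reductive group over a non-archimedean local field $F$ of residue characteristic $p$, and let $\ell\neq p$ be a prime. For complex coefficients, Ohara identified the affine Hecke algebra of a depth-zero block of $G(F)$ with that of a unipotent block.

We prove a reduction to the unipotent case for the whole category, with coefficients in $\Zl$ or $\Fl$. Suppose that $G$ splits over an unramified extension, has connected center, and that $\ell\nmid|\pi_1(G_{\mathrm{der}})|$. Then the depth-zero category is a product of unipotent categories of the groups predicted by Dat's conjecture, including for isolated parameters. For arbitrary $G$ and $\ell\geq5$ we obtain such a reduction up to passing to equivariant objects. By work of Dat and Fintzen, it extends to all depths when $G$ is tame and $p$ is large. We also show that the unipotent category modulo $\ell^n$ is an $\ell$-adically locally constant function of the cardinality of the residue field, even as $p$ varies.
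\end{abstract}

\tableofcontents

\section{Introduction}

Much of the representation theory of a $p$-adic group is expected to reduce to the unipotent representations of smaller groups. Over $\mathbb C$ one can approach this through types. Adler, Fintzen, Mishra and Ohara \cite{AFMO} reduced the Hecke algebras of tame types to depth zero, and Ohara \cite{Oha} matched their affine parts with those of unipotent types. With integral or modular coefficients, blocks are no longer governed by these algebras. In this paper we carry out the reduction from depth zero to the unipotent case for such coefficients.

To state the results, let $F$ be a non-archimedean local field whose residue field has $q$ elements and characteristic $p$. Let $G$ be a connected reductive $F$-group. Fix a prime $\ell\neq p$, put $\cO=W(\Fl)$, and let $\Lambda$ be a commutative $\cO$-algebra, such as $\Zl$ or $\Fl$. Write $\Rep^0_\Lambda(G(F))$ for the category of smooth depth-zero representations. If $G$ splits over an unramified extension, Lanard \cite{Lan18} decomposed it as
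\[
\Rep^0_\Lambda(G(F))=\prod_\phi\Rep_\Lambda^\phi(G(F)),
\]
where $\phi$ runs over tame inertial parameters of order prime to $\ell$. The factor $\Rep^1_\Lambda(G(F))$ is the \emph{unipotent category}. Dat's functoriality principle \cite{Dat17,Dat18} predicts that, when the centralizer of $\phi$ in the dual group is connected, $\Rep^\phi_\Lambda(G(F))$ is a product of unipotent categories of groups dual to that centralizer; see also \cite{Lan21a}. We prove this under the following hypothesis.
\begin{itemize}
\item[(H)] $G$ splits over an unramified extension of $F$, its center is a torus, and $\ell$ does not divide the order of $\pi_1(G_{\mathrm{der}})$.
\end{itemize}

\begin{theorem}\label{thmA}
Assume \textup{(H)}, and suppose that $\Rep^\phi_\cO(G(F))\neq0$. There is a connected reductive $F$-group $H$, split over an unramified extension and with dual group $Z_{\widehat G}(\phi)$, and a $\Lambda$-linear equivalence
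\[
\Rep^\phi_\Lambda(G(F))\simeq\prod_{c\,\in\,\ker(H^1(F,H)\to H^1(F,G))}\Rep^1_\Lambda(H_c(F)).
\]
Here $H_c$ is the pure inner twist by $c$, and the map on $H^1$ is induced by $\pi_1(H)\to\pi_1(G)$.
\end{theorem}

The group $Z_{\widehat G}(\phi)$ need not be a Levi subgroup, and $p$ is arbitrary. For the unramified forms of $\mathrm{GL}_n$, $\mathrm{GSp}_{2n}$, $G_2$, $F_4$ and $E_8$, every $\ell\neq p$ is allowed.

Without (H) we obtain a weaker conclusion. Let $G(F)^\circ$ be the subgroup generated by the parahoric subgroups. It equals $G(F)$ if $G$ is semisimple and simply connected.

\begin{theorem}\label{thmB}
Let $G$ be arbitrary. Suppose that $\ell\geq5$, or that $G$ splits over an unramified extension. Then there is a finite product decomposition
\[
\Rep^0_\Lambda(G(F)^\circ)\simeq\prod_{\ft}\Rep^1_\Lambda(G_\ft(F)^\circ)^{\Gamma_\ft}.
\]
Each $G_\ft$ splits over an unramified extension, $\Gamma_\ft$ is an explicit subgroup of the affine Weyl group of $G$, and the superscript denotes equivariant objects.
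\end{theorem}

Both theorems apply in positive depth through the work of Dat and Fintzen \cite{DF}; see Corollary~\ref{cor:posdepth}. The proofs give a model of the category in which $F$ appears only through $q$. This has a consequence that compares different residue characteristics. We say that two groups satisfying (H), possibly over different fields, \emph{have the same type} if their root data and alcoves can be identified compatibly with the Galois actions.

\begin{theorem}\label{thmC}
Fix $n\geq1$ and put $\Lambda=\cO/\ell^n$.
\begin{enumerate}
\item Let $G$ satisfy \textup{(H)}. There is an $N$ with the following property. If $G'$ is a group of the same type over a local field $F'$ of residue cardinality $q'\equiv q \pmod{\ell^N}$, then
\[
\Rep^1_\Lambda(G(F))\simeq\Rep^1_\Lambda(G'(F')).
\]
\item Fix a root datum and an integer $a$. Let $F$ run over all local fields with $p\neq\ell$ and $v_\ell(q^{2(\ell-1)}-1)\leq a$, and let $G$ run over the groups with this root datum that satisfy \textup{(H)}. Then the categories $\Rep^\phi_\Lambda(G(F))$ form finitely many equivalence classes.
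\end{enumerate}
\end{theorem}

Part (2) is an analogue of Donovan's conjecture for $p$-adic groups. Part (1) is reminiscent of the comparison of fusion systems in \cite{BMO}.

For $\mathrm{GL}_n$, Theorem~\ref{thmA} is due to Dat \cite{Dat18}. He glued the Morita equivalences of Bonnaf\'e and Rouquier \cite{BoR} along the building. Those equivalences require a Levi subgroup, so they do not reach isolated parameters. In characteristic zero, related results include endoscopy for Hecke categories \cite{LY,DLYZ}, Zhu's tame categorical correspondence \cite{Zhu}, and the comparisons in \cite{Oha,Mis}. What is new here is the reduction with integral and modular coefficients. We do not prove Dat's conjecture outside (H), and we do not study compatibility with a local Langlands correspondence.

\subsection*{Sketch of the proof of the main theorem and the structure of the paper}

The depth-zero category is a limit of categories of representations of the finite reductive quotients of parahoric subgroups. Equivalences for these finite groups one at a time would not be enough, since they must be coherent along the building. We therefore construct a combinatorial model that is functorial in the finite group.

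In Section~\ref{sec:trace} we define \emph{trace functors} on multiplicative Soergel bimodules and reduce them to trivial monodromy, using the combinatorics of Lusztig and Yun \cite{LY}.

In Section~\ref{sec:finite} we identify representations of a pinned finite reductive group with trace functors, compatibly with Harish-Chandra restriction. The main external input is the trace theorem of Eteve and Zhu, which we need only over $\Fl$. The idea of obtaining a Jordan decomposition from that theorem is Eteve's \cite{Ete25}, and the use of a Whittaker model as Soergel functor goes back to \cite{BY,BR}.

In Section~\ref{sec:padic} we glue. An alcove of $H$ is a union of alcoves of $G$, and a convexity argument shows that the limit is unchanged by this subdivision. It remains to make the stabilizer of an alcove act without a cocycle, which is where (H) is needed.

\subsection*{General notation}

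Categories and functors are $\cO$-linear, and limits of categories are pseudo-limits. Representations over $\Lambda$ are the $\Lambda$-module objects in the category of representations over $\cO$. It therefore suffices to prove Theorems~\ref{thmA} and~\ref{thmB} for $\Lambda=\cO$, and we omit the subscript in that case. We write $k$ for an algebraic closure of $\mathbb F_q$.

\section{Trace functors on Soergel bimodules}\label{sec:trace}

Let $Y$ be the cocharacter lattice of a based root datum, with roots $\Phi\supset\Phi^+$, Weyl group $W$ and simple reflections $J$. Let $\sigma=q\sigma_0$, where $\sigma_0$ is an automorphism of finite order of the based root datum. Put $R=\cO[[Y\otimes\Z_\ell]]$, and write $e^y\in R$ for the image of $y\in Y$.

Let $\Theta$ be the group of characters $Y\to\cO^\times$ of finite order prime to $p\ell$. Fix a finite subset $\fo\subset\Theta$ stable under $W$ and $\sigma$. Put $\bR=\prod_{\theta\in\fo}R$, with idempotents $1_\theta$, and
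\[
[y]=(\theta(y)e^y)_{\theta\in\fo}\in\bR .
\]
An automorphism $\gamma$ of $Y[1/p]$ that preserves $\fo$ acts on $\bR$ by $[y]\mapsto[\gamma y]$. Let $\bR_\gamma$ be the bimodule $\bR$ with right action twisted by $\gamma$. Conjugation by $\bR_\gamma$ is transport of structure along $\gamma$.

If $wy\neq vy$, then $[wy]-[vy]$ is a non-zero-divisor in $\bR$ and in $\bR/\ell^n$. Hence
\begin{equation}\label{eq:nohom}
\Hom(\bR_w,\bR_v)=0\qquad(w\neq v\text{ in }W),
\end{equation}
and the same holds modulo $\ell^n$. For a reflection $s$ with coroot $\alpha^\vee$, define the bimodule
\[
B_s=\{(x,x')\in\bR\oplus\bR_s : x\equiv x' \bmod ([\alpha^\vee]-1)\}.
\]
Let $\cB(J,\fo)$ be the smallest full subcategory of bimodules that contains $\bR$ and the $B_s$ for $s\in J$, and is closed under tensor products, finite direct sums and direct summands. It is stable under $\sigma$, because $[q\alpha^\vee]-1$ and $[\alpha^\vee]-1$ generate the same ideal. The left and right actions of $R^W$ agree on its objects.

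\begin{definition}
A \emph{trace functor} is a functor $M$ from $\cB(J,\fo)\otimes\bR_\sigma$ to $\cO$-modules, together with natural isomorphisms
\[
c_{A,P}\colon M(A\otimes P)\to M(P\otimes A)\qquad(A\in\cB(J,\fo),\ P\in\cB(J,\fo)\otimes\bR_\sigma)
\]
such that $c_{A\otimes A',P}=c_{A',P\otimes A}\circ c_{A,A'\otimes P}$. We denote the category of trace functors by $\TF(J,\fo,\sigma)$.
\end{definition}

When $\fo=\{1\}$ we write $\cB(J)$ and $\TF(J,\sigma)$. These depend only on $Y\otimes\Z_\ell$, on the reflections and the $\Z_\ell$-lines spanned by their coroots, and on $\sigma$. In particular they make sense for any $q\in\Z_\ell^\times$ of infinite order.

\begin{lemma}\label{lem:finite}
Every trace functor is killed by the ideal $\mathfrak I_\sigma\subset R^W$ generated by the elements $f-\sigma(f)$. The ring $R/\mathfrak I_\sigma R$ is finite over $\cO$.
\end{lemma}

\begin{proof}
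The cocycle condition forces $c_{\bR,P}=\mathrm{id}$. By naturality, the left and right actions of $\bR$ on $P$ agree after applying $M$. The right action of $f\in R^W$ on $P$ is the left action of $\sigma(f)$, which gives the first claim.

A homomorphism from $R$ to a field that kills $\mathfrak I_\sigma$ is invariant under $w\sigma$ for some $w\in W$. It therefore factors through the group ring of $(Y\otimes\Z_\ell)/(w\sigma-1)$. This group is finite since $q$ is not a root of unity.
\end{proof}

For $\theta\in\fo$, let $\Phi_\theta=\{\alpha\in\Phi:\theta(\alpha^\vee)=1\}$, and let $J_\theta$ be the set of simple reflections of $\Phi_\theta^+=\Phi_\theta\cap\Phi^+$. Call $w\in W$ \emph{$\theta$-positive} if $w\Phi_\theta^+=\Phi_{w\theta}^+$.

Let $\mathcal K_J$ be the following groupoid. Its objects are the pairs $(\theta,\tau)$ with $\theta\in\fo$ and $\tau\in W\sigma$, such that $\tau$ fixes $\theta$ and preserves $J_\theta$. Its morphisms $(\theta,\tau)\to(w\theta,w\tau w^{-1})$ are the $\theta$-positive elements $w$. Transport of structure makes $(\theta,\tau)\mapsto\TF(J_\theta,\tau)$ a diagram on $\mathcal K_J$.

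\begin{proposition}\label{prop:endo}
Restriction gives an equivalence
\[
\TF(J,\fo,\sigma)\simeq\lim_{(\theta,\tau)\in\mathcal K_J}\TF(J_\theta,\tau).
\]
It commutes with restriction to $\sigma$-stable subsets of $J$, and with isomorphisms of the data.
\end{proposition}

\begin{proof}
Let $\cB_\theta$ be the copy of $\cB(J_\theta)$ on the factor $1_\theta\bR=R$. Let $s\in J$ have root $\alpha$. If $\alpha\in\Phi_\theta$, then $s\in J_\theta$ and $B_s1_\theta\in\cB_\theta$. Otherwise $[\alpha^\vee]-1$ is a unit at $\theta$ and at $s\theta$. In that case $s$ is $\theta$-positive and $B_s1_\theta=\bR1_\theta\oplus\bR_s1_\theta$.

If $w\neq1$ is $\theta$-positive, choose a simple root $\alpha$ with $w\alpha<0$. Then $\alpha\notin\Phi_\theta$, and $ws_\alpha$ is $s_\alpha\theta$-positive. By induction on the length, $\bR_w1_\theta\in\cB(J,\fo)$.

Next, let $\beta$ be simple in $\Phi_\theta$ but not in $\Phi$. Choose a simple root $\alpha$ with $\langle\beta,\alpha^\vee\rangle>0$. Then $\alpha\notin\Phi_\theta$, since distinct simple roots of $\Phi_\theta$ pair non-positively. So $s_\alpha$ is $\theta$-positive and lowers the height of $\beta$. By induction, some $\theta$-positive element makes $\beta$ simple. Conjugating shows that $\cB_\theta\subset\cB(J,\fo)$.

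Consider the bimodules $A\otimes\bR_w1_\theta$, with $w$ $\theta$-positive and $A\in\cB_{w\theta}$. They lie in $\cB(J,\fo)$, and the first paragraph shows that their direct sums are stable under tensoring with each $B_s$. Such a bimodule is a summand of one filtered by the $\bR_{uw}1_\theta$, with $u\in\langle J_{w\theta}\rangle$. By \eqref{eq:nohom}, there are no nonzero maps between those attached to different pairs $(w,\theta)$. Hence
\begin{equation}\label{eq:crossed}
\cB(J,\fo)=\bigoplus_{\theta}\ \bigoplus_{w\ \theta\text{-positive}}\cB_{w\theta}\otimes\bR_w1_\theta .
\end{equation}

A trace functor $M$ vanishes on $1_\theta P1_{\theta'}$ for $\theta\neq\theta'$. By \eqref{eq:crossed}, it is therefore determined as a functor by its restrictions $M_{\theta,\tau}$ to the categories $\cB_\theta\otimes R_\tau$, for $(\theta,\tau)\in\mathcal K_J$.

The maps $c_{A,P}$ with $A\in\cB_\theta$ make $M_{\theta,\tau}$ a trace functor. Those with $A=\bR_w1_\theta$ identify $M_{w\theta,w\tau w^{-1}}$ with the transport of $M_{\theta,\tau}$, multiplicatively in $w$. The remaining content of the cocycle condition comes from $\bR_w\otimes A\simeq w(A)\otimes\bR_w$. It says that these identifications are morphisms of trace functors.

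Conversely, such a family defines $c_{A,P}$ on each summand of \eqref{eq:crossed} by composition, and the same relations give the cocycle condition. The compatibilities hold because the functor is given by restriction.
\end{proof}

\section{Representations of finite reductive groups}\label{sec:finite}

\subsection{The set-up}

Let $\sG$ be a connected reductive group over $k$, with the Frobenius endomorphism $\sigma$ of an $\mathbb F_q$-structure. We pass to perfections, so that $\sigma$ is an automorphism. Fix a $\sigma$-stable pair $\sT\subset\mathsf B=\sT\sU$, and let $\sU^-$ be the opposite of $\sU$. A \emph{pinning} is a $\sigma$-stable family of isomorphisms from the negative simple root groups to $\mathbb G_a$. Their sum is a homomorphism $\psi\colon\sU^-\to\mathbb G_a$.

Put $Y=X_*(\sT)$, and fix a generator of the tame fundamental group of $\mathbb G_{m,k}$. Then $\Theta$ is the set of Kummer local systems on $\sT$ of order prime to $\ell$, and we are in the situation of Section~\ref{sec:trace}.

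Elements of $\Theta$ fixed by $w\sigma$ correspond to characters of $\sT^{w\sigma}$ of order prime to $\ell$. Let $b_\fo\in\cO[\sG^\sigma]$ be the sum of the Brou\'e--Michel idempotents \cite{BM} of the series that meet $\fo$. Let $\Rep^\fo(\sG^\sigma)$ be the category of left $\cO[\sG^\sigma]b_\fo$-modules. For $\fo=\{1\}$ this is the sum of the unipotent $\ell$-blocks.

\subsection{Main result of this section}

\begin{proposition}\label{prop:finite}
A pinning determines an equivalence
\[
\Rep^\fo(\sG^\sigma)\simeq\TF(J,\fo,\sigma).
\]
These equivalences are pseudo-natural for $\sigma$-equivariant isomorphisms of pinned groups and for passage to $\sigma$-stable standard Levi subgroups. For the latter, Harish-Chandra restriction corresponds to restriction of trace functors.
\end{proposition}

The proof occupies the rest of this section.

\subsection{Tilting sheaves and the Soergel functor}

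Let $\Lambda=\cO/\ell^n$, write $\bR_\Lambda=\bR/\ell^n$, and let $\mathfrak m$ be the radical of $\bR_\Lambda$. We use the ind-monodromic Hecke category $\cH$ of \cite[\S4]{Zhu}. It consists of the $\sU$-bi-equivariant complexes of \'etale $\Lambda$-sheaves on $\sG$ whose cohomology sheaves on each Bruhat cell are tame ind-local systems with prime-to-$\ell$ monodromy in $\fo$. The convolution $\star$ is $!$-pushforward along $\sG\times^{\sU}\sG\to\sG$. On this category, $*$-convolution differs from it only by a shift.

For $\sG=\sT$, this is the derived category $\cH_\sT$ of $\mathfrak m$-torsion $\bR_\Lambda$-modules. Its unit $\one$ is the injective hull of $\bR_\Lambda/\mathfrak m$, placed in degree $-\dim\sT$, and $\End(\one)=\bR_\Lambda$.

For $w\in W$, pull $\one[\ell(w)]$ back to the cell $\mathsf Bw\mathsf B$, where $\ell(w)$ is the length. Let $\Delta_w$ and $\nabla_w$ be its $!$- and $*$-extensions. The following facts are standard; see \cite[Appendix A]{BY}, \cite{BR} and \cite[\S4]{Zhu}.
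\begin{enumerate}
\item[(i)] $\RHom(\Delta_w,\nabla_v)$ is $\bR_\Lambda$ if $w=v$, and zero otherwise.
\item[(ii)] If lengths add, then $\Delta_w\star\Delta_v\simeq\Delta_{wv}$ and $\nabla_w\star\nabla_v\simeq\nabla_{wv}$. The objects $\Delta_w$ and $\nabla_{w^{-1}}$ are inverse to each other.
\item[(iii)] For $s\in J$ with coroot $\alpha^\vee$, the cone of $\Delta_s\to\nabla_s$ is the cone $C_s$ of $[\alpha^\vee]-1\colon\one\to\one$.
\end{enumerate}
Put $\Xi_s=\nabla_s\times_{C_s}\one$. There are triangles
\begin{equation}\label{eq:xi}
\Delta_s\to\Xi_s\xrightarrow{a}\one,\qquad \one\xrightarrow{b}\Xi_s\to\nabla_s,\qquad\text{with } ab=\pm([\alpha^\vee]-1).
\end{equation}

An object is \emph{tilting} if it is a finite iterated extension of objects $\Delta_w1_\theta$, and also of objects $\nabla_w1_\theta$. Let $\cT_n$ be the category of tilting objects. By (i), $\RHom$ between tilting objects is a finite projective $\bR_\Lambda$-module in degree zero, and it commutes with reduction of coefficients.

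As usual, the indecomposable tilting objects are indexed by $W\times\fo$. By (ii) and \eqref{eq:xi}, each is a summand of a product of the $\Xi_s$, and $\cT_n$ is closed under $\star$. It is also closed under duals, since duality exchanges $\Delta_w$ and $\nabla_{w^{-1}}$. Thus $\cT=\lim_n\cT_n$ is a rigid monoidal category with finitely many indecomposable objects.

Let $\mathcal W$ be the category of complexes on $\sG$ that are left $(\sU^-,\psi)$-equivariant, for a fixed Artin--Schreier sheaf, and satisfy the same conditions as $\cH$ on the right. Such complexes are clean extensions from the big cell. So restriction to $\sT$ is an equivalence $\mathcal W\simeq\cH_\sT$. Let $\one_\psi\in\mathcal W$ correspond to $\one$. The category $\cH$ acts on $\mathcal W$ on the right, and we set
\[
\V(A)=\RHom(\one_\psi,\one_\psi\star A).
\]
Left and right monodromy make its cohomology groups into bimodules.

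\begin{lemma}\label{lem:soergel}
The functor $\V$ induces a monoidal equivalence $\cT\simeq\cB(J,\fo)$. It is equivariant for $\sigma$, and is pseudo-natural for pinned isomorphisms and for inclusions of standard Levi subgroups.
\end{lemma}

\begin{proof}
A computation in $\mathrm{SL}_2$ shows that $-\star\Delta_s$, viewed on $\cH_\sT$, is computed stalkwise by $R\Gamma_c(\mathbb G_m,\mathcal L\otimes\mathcal L_\psi)[1]$. Here $\mathcal L$ is tame and $\mathcal L_\psi$ is a nontrivial Artin--Schreier sheaf. This complex lies in degree zero. So $-\star\Delta_s$ is an exact autoequivalence of torsion modules, and it preserves $\one$. The left and right monodromies of $\Delta_s$ differ by $s$. Therefore $\V(\Delta_s)\simeq\bR_s/\ell^n$, and likewise for the inverse $\nabla_s$.

It follows that $\one_\psi\star A$ is a summand of a finite sum of copies of $\one_\psi$ whenever $A$ is an extension of objects $\Delta_w1_\theta$. On such objects $\V$ lies in degree zero and is exact. The map $f\otimes g\mapsto(f\star A')\circ g$ is then an isomorphism $\V(A)\otimes\V(A')\to\V(A\star A')$. So $\V$ is monoidal on $\cT_n$, and $\V(\Delta_w)\simeq\bR_w/\ell^n$.

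We next prove full faithfulness. Monoidal functors preserve duals, so it suffices to treat $\Hom(A,\one)$ for $A\in\cT_n$. Let $A_1$ be the restriction of $A$ to the closed cell, extended by zero. It is a summand of a sum of copies of $\one$, and $\Hom(A,\one)=\Hom(A_1,\one)$. The kernel of the surjection $\V(A)\to\V(A_1)$ is filtered by the $\bR_w1_\theta/\ell^n$ with $w\neq1$. By \eqref{eq:nohom},
\[
\Hom(\V(A),\bR_\Lambda)=\Hom(\V(A_1),\bR_\Lambda)=\Hom(A_1,\one).
\]
Passing to the limit over $n$ gives a fully faithful monoidal functor from $\cT$ to $\bR$-bimodules.

By \eqref{eq:xi}, $\V(\Xi_s)$ embeds in $\bR\oplus\bR_s$. The image surjects onto each factor and meets $\bR$ in $([\alpha^\vee]-1)\bR$. By Goursat's lemma, it is the fiber product over an isomorphism between the quotients of the two factors by $[\alpha^\vee]-1$. That isomorphism is multiplication by a unit, which lifts to $\bR$. Hence $\V(\Xi_s)\simeq B_s$, and the essential image is $\cB(J,\fo)$.

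Equivariance for $\sigma$ and for pinned isomorphisms holds by transport of structure. Let $\mathsf P$ be a standard parabolic subgroup with Levi factor $\mathsf L\supset\sT$. Pullback to $\mathsf P$ followed by extension by zero is a monoidal functor $\cH_{\mathsf L}\to\cH_\sG$, and it preserves tilting objects. By base change, the restriction functor $\mathcal W_\sG\to\mathcal W_{\mathsf L}$ is $\cH_{\mathsf L}$-linear. It is an equivalence that preserves $\one_\psi$. This identifies the two functors $\V$, transitively in $\mathsf L$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:finite}}

For $A\in\cH$, let $\ch(A)$ be the compactly supported cohomology of $\sG/\sU$ with coefficients in the pullback of $A$ along $g\mapsto g^{-1}\sigma(g)$. We regard it as a complex of right $\sG^\sigma$-modules. For example, $\ch(\Delta_w)[-\ell(w)]$ is the $\fo$-part of the cohomology of the Deligne--Lusztig variety $Y(\dot w)$. We normalize the correspondence defining $b_\fo$, which is otherwise ambiguous up to inversion, so that $b_\fo$ acts on it as the identity.

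More generally, $\ch(A_0\star\dots\star A_m)$ is the cohomology of $(\sG/\sU)^{m+1}$ with coefficients in
\[
A_0(g_0^{-1}g_1)\otimes\dots\otimes A_m(g_m^{-1}\sigma(g_0)).
\]
The partial Frobenius maps $(g_0,\dots,g_m)\mapsto(g_1,\dots,g_m,\sigma(g_0))$ give coherent isomorphisms
\begin{equation}\label{eq:cyclic}
\ch(A\star A')\simeq\ch(A'\star\sigma_*A).
\end{equation}

We use the following theorem. Part (1) is in \cite{Ete24a} and \cite[\S4]{Zhu}, and part (2) is in \cite{Ete24b} and \cite[\S4]{Zhu}. It is stated there for all tame monodromies at once, and our case is a direct factor.

\begin{theorem}[Eteve, Zhu]\label{thm:trace}
Let $\Lambda=\Fl$.
\begin{enumerate}
\item The functor $\ch$, with the structure \eqref{eq:cyclic}, identifies the categorical trace of $\sigma$ on $\cH$ with the derived category of right $\Lambda[\sG^\sigma]b_\fo$-modules. Here the trace is the colimit of the $\sigma$-twisted cyclic bar construction $\cH^{\otimes\bullet+1}$ in presentable $\Lambda$-linear $\infty$-categories.
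\item If $A$ is tilting, then $\ch(A)$ is a finitely generated projective module in degree zero.
\end{enumerate}
\end{theorem}

Part (2) lifts to $\cO/\ell^n$, since a bounded complex is a projective module if its derived reduction modulo $\ell$ is. In the limit, each $A\in\cT$ gives a finitely generated projective $\cO[\sG^\sigma]b_\fo$-module $\ch(A)$. For $V\in\Rep^\fo(\sG^\sigma)$, put
\[
M_V(\V(A)\otimes\bR_\sigma)=\ch(A)\otimes_{\cO[\sG^\sigma]}V .
\]
By \eqref{eq:cyclic} and Lemma~\ref{lem:soergel}, $M_V$ is a trace functor. We show that $V\mapsto M_V$ is the required equivalence.

\emph{Step 1: objects killed by $\ell$.} Let $\Lambda=\Fl$. Let $A_0$ be the sum of the indecomposable tilting objects, and put $E=\End(A_0)$. This is a finite algebra over $\bR_\Lambda$, acting by right monodromy. Since $\RHom(A_0,A_0)=E$, there is a colimit-preserving functor $D(E)\to\cH$ with $E\mapsto A_0$, which is fully faithful on perfect complexes.

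Let $K$ be the Koszul complex on generators of $\mathfrak m$. The object $K\otimes A_0$ is constructible, hence compact. It generates $\cH$, because every $\Delta_w$ lies in the thick subcategory generated by $A_0$. So $\cH$ is equivalent to the $\mathfrak m$-torsion subcategory of $D(E)$, with $A_0$ corresponding to $R\Gamma_{\mathfrak m}(E)$. Consequently, evaluation at $(A_0,\dots,A_0)$ identifies colimit-preserving functors $\cH^{\otimes m}\to D(\Lambda)$ with torsion complexes of $E^{\otimes m}$-modules.

Now take colimit-preserving functors to $D(\Lambda)$ on both sides of Theorem~\ref{thm:trace}(1). This gives
\[
D(\Lambda[\sG^\sigma]b_\fo)\simeq\operatorname{Tot}\operatorname{Fun}^L(\cH^{\otimes\bullet+1},D(\Lambda)),\qquad V\mapsto\ch(-)\otimes^LV .
\]
The module $\ch(A_0)$ is projective, and it is a generator because $A_0$ generates $\cH$. So $V$ lies in degree zero exactly when the corresponding functors send tilting objects to degree zero.

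In cosimplicial degree $m$, the functors with this property form the ordinary category of multilinear torsion functors on $\cT_1^{m+1}$. The totalization of these ordinary categories is the category of torsion trace functors on $\cT_1=\cB(J,\fo)/\ell$. By Lemma~\ref{lem:finite}, the torsion condition is automatic. Thus $V\mapsto M_V$ is an equivalence on objects killed by $\ell$.

\emph{Step 2: all objects.} Since $\cB=\cB(J,\fo)$ is rigid, trace functors are modules over its twisted horizontal trace $\mathcal E$; see \cite[\S3]{BPW}. This category has the objects of $\cB\otimes\bR_\sigma$, and
\[
\mathcal E(P,P')=\int^{A\in\cB}\Hom(A\otimes P,P'\otimes A).
\]
Let $A_0$ be an additive generator of $\cB$. The coend is a quotient of $\Hom(A_0\otimes P,P'\otimes A_0)$, and it is killed by $\mathfrak I_\sigma$. By Lemma~\ref{lem:finite}, it is finite over $\cO$.

Put $P_0=A_0\otimes\bR_\sigma$. Up to Morita equivalence, $V\mapsto M_V$ is restriction along
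\[
\mathcal E(P_0,P_0)\to\End_{\sG^\sigma}(\ch(A_0)).
\]
By Step 1, this map is an isomorphism modulo $\ell$. Its source is finite over $\cO$ and its target is finite free. So it is an isomorphism by Nakayama's lemma.

\emph{Step 3: naturality.} Naturality for pinned isomorphisms holds by transport of structure. Let $\mathsf P$ be a $\sigma$-stable standard parabolic subgroup with Levi factor $\mathsf L$, and let $A_0,\dots,A_m$ now denote arbitrary objects that come from $\cH_{\mathsf L}$. The coefficient sheaf on $(\sG/\sU)^{m+1}$ is then supported on
\[
\sG^\sigma\times^{\mathsf P^\sigma}(\mathsf P/\sU)^{m+1}.
\]
This subvariety is stable under partial Frobenius. Hence $\ch_\sG$ restricted to $\cH_{\mathsf L}$ is the Harish-Chandra induction of $\ch_{\mathsf L}$, compatibly with \eqref{eq:cyclic} and transitively in $\mathsf L$.

So the restriction of $M_V$ is the trace functor of the coinvariants of $V$ under the unipotent radical of $\mathsf P^\sigma$. These agree with the invariants, since $p$ is invertible. This proves Proposition~\ref{prop:finite}.\qed

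\section{Blocks of $p$-adic groups}\label{sec:padic}

\subsection{Notation}

Let $\breve F$ be the completion of the maximal unramified extension of $F$, with Frobenius $\sigma$. Choose a maximal $\breve F$-split torus $S$ of $G$, defined over $F$, whose reduced apartment $\cA$ contains a $\sigma$-stable alcove $\fa$. Put $Y=X_*(S)$, and let $\sT$ be the special fiber of $S$.

Let $\widetilde W=\Waff\rtimes\Omega$ be the Iwahori--Weyl group, with simple reflections $\mathbb S$. It acts on $Y$ through the finite Weyl group. We let $\sigma$ act on $Y[1/p]$ as $q$ times its Galois action. We have $G(F)/G(F)^\circ=\Omega^\sigma$. For a subgroup $\Omega'\subset\Omega^\sigma$, let $G(F)_{\Omega'}$ be its preimage in $G(F)$.

Let $\fH$ be the set of affine root hyperplanes in $\cA$. Each $h\in\fH$ has a coroot $\pm\alpha_h^\vee\in Y$, coming from the reductive quotient at a generic point of $h$. A subset $J\subset\mathbb S$ that generates a finite group $W_J$ gives a facet $\ff_J$ of $\fa$ and a reductive quotient $\sG_J\supset\sT$. For $J\subset J'$, the group $\sG_J$ is a standard Levi subgroup of $\sG_{J'}$. Below, $J$ always denotes a $\sigma$-stable subset of this kind.

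An \emph{affine pinning} is a $\sigma$-stable family of isomorphisms from the negative simple root groups of the $\sG_{\{s\}}$, for $s\in\mathbb S$, to $\mathbb G_a$. One exists by Hilbert's Theorem 90. It pins all the $\sG_J$ compatibly.

\subsection{Review of \cite{Lan21b}}

Write $G_\ff^+$ for the pro-$p$ radical of the parahoric subgroup of a facet $\ff$ in the building of $G(F)$. The following theorem is due to Lanard \cite{Lan21b}, extending work of Wang for $\mathrm{GL}_n$.

\begin{theorem}\label{thm:lanard}
The functor $V\mapsto(V^{G_\ff^+})_\ff$ is an equivalence from $\Rep^0(G(F))$ to the category of equivariant coefficient systems $(V_\ff)$ on the building with the following properties. The group $G_\ff^+$ acts trivially on $V_\ff$, and $V_\ff\to V_{\ff'}^{G_\ff^+}$ is an isomorphism whenever $\ff'\subset\overline\ff$. The inverse functor is $H_0$.
\end{theorem}

The same holds for $G(F)_{\Omega'}$, as one sees by inducing to $G(F)$.

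Let $\fo\subset\Theta$ be finite and stable under $\widetilde W$ and $\sigma$. Let $\Rep^\fo(G(F)_{\Omega'})$ consist of the depth-zero representations whose invariants at each $\ff_J$ lie in $\Rep^\fo(\sG_J^\sigma)$. Taking for $\fo$ all characters fixed by some element of $\widetilde W\sigma$ gives the whole depth-zero category. If $G$ splits over $\breve F$, the parameters $\phi$ are the $\sigma$-stable Weyl group orbits $\fo$ in $\Theta$, and $\Rep^\phi=\Rep^\fo$.

The closure of $\fa^\sigma$ is a strict fundamental domain for $G(F)^\circ$. Therefore
\[
\Rep^\fo(G(F)^\circ)\simeq\mathcal L^\fo:=\lim_J\Rep^\fo(\sG_J^\sigma),
\]
the limit being taken along Harish-Chandra restriction.

Let $N$ be the stabilizer of $\fa$ in $N_G(S)(\breve F)$, modulo the pro-unipotent radical of the parahoric subgroup of $Z_G(S)(\breve F)$. It is an extension of $\Omega$ by $\sT(k)$. Then $\Rep^\fo(G(F)_{\Omega'})$ is the category of objects of $\mathcal L^\fo$ that are equivariant for the preimage of $\Omega'$ in $N^\sigma$, in such a way that $\sT^\sigma$ acts through the groups $\sG_J^\sigma$.

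\subsection{The stabilizer of an alcove}

\begin{lemma}\label{lem:rigid}
Assume \textup{(H)}, let $\fo$ be a single orbit, and fix an affine pinning. Then $\Omega^\sigma$ acts on the diagram $(\sG_J)$ by pinned isomorphisms. For every $\Omega'\subset\Omega^\sigma$,
\[
\Rep^\fo(G(F)_{\Omega'})\simeq(\mathcal L^\fo)^{\Omega'}.
\]
\end{lemma}

\begin{proof}
Let $A\subset N$ be the stabilizer of the pinning. Its intersection with $\sT$ is the special fiber $\mathsf Z$ of the center, which is a torus. We claim that $A$ is abelian and surjects onto $\Omega$. This is familiar from simple supercuspidal representations \cite{GR}, and we recall the argument.

Suppose first that $G$ is adjoint and absolutely simple, and take its split form over $\Z$. Let $X\in\mathfrak g\otimes\Z[t^{\pm1}]$ be the sum of the Chevalley vectors of the affine simple roots. By Kostant \cite{Kos}, $X$ is regular semisimple over $\mathbb C((t))$, and its centralizer is a Coxeter torus. This torus normalizes the Iwahori subgroup and surjects onto $\Omega$.

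Hence each $\omega\in\Omega$ has a unique monomial lift $\dot\omega$ that fixes $X$. It differs from a lift over $\Z[t^{\pm1}]$ by signs on the simple roots, so it is itself defined over $\Z[t^{\pm1}]$. The $\dot\omega$ lie in one torus, so their commutators in the simply connected cover are trivial.

Up to conjugation by $\sT$, every pinning over $k$ arises by specializing $t$ to a uniformizer. For general $G$, apply this to each simple factor and use that $\sT$ surjects onto the adjoint torus. This proves the claim.

By Lang's theorem, $A^\sigma$ is an abelian extension of $\Omega^\sigma$ by $\mathsf Z^\sigma=Z_\ell\times Z_{\ell'}$. Here $Z_\ell$ and $Z_{\ell'}$ are the $\ell$-part and the prime-to-$\ell$ part. Since $\mathsf Z$ is central, $A^\sigma$ acts on the diagram through $\Omega^\sigma$.

By (H), $\Omega^\sigma$ has no $\ell$-torsion, so $\mathrm{Ext}^1(\Omega^\sigma,Z_\ell)=0$. Thus $A^\sigma$ contains an extension $A'$ of $\Omega^\sigma$ by $Z_{\ell'}$. On $\mathcal L^\fo$, the group $Z_{\ell'}$ acts by a single character $\chi$. This character extends to the abelian group $A'$, because the roots of unity in $\cO$ of order prime to $\ell$ form a divisible group. Twisting by the inverse of this extension turns $A'$-equivariant objects on which $Z_{\ell'}$ acts by $\chi$ into $\Omega^\sigma$-equivariant objects. The same applies to subgroups.
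\end{proof}

\subsection{A model for the depth-zero category}

In this subsection, either $G$ and $\fo$ are arbitrary and $\Omega'=1$, or the hypotheses of Lemma~\ref{lem:rigid} hold. Put $\Gamma=\Waff\rtimes\Omega'$.

For $\theta\in\fo$, let $\fH_\theta=\{h\in\fH:\theta(\alpha_h^\vee)=1\}$. This is an affine reflection arrangement. A \emph{triple} $\ft=(\theta,\fc,\tau)$ consists of
\begin{itemize}
\item a character $\theta\in\fo$,
\item a chamber $\fc$ of $\fH_\theta$, and
\item an element $\tau\in\Waff\sigma$ that fixes $\theta$, preserves $\fc$, and has a fixed point in $\cA$.
\end{itemize}
The group $\Gamma$ acts on triples. Let $\Gamma_\ft$ be the stabilizer of $\ft$, and define
\[
\cU(\ft)=\lim_I\TF(I,\tau).
\]
Here $I$ runs over the $\tau$-stable sets of walls of $\fc$ with non-empty intersection, and the transition functors are restrictions. The group $\Gamma_\ft$ acts on $\cU(\ft)$ through its actions on $Y$ and on the walls.

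\begin{theorem}\label{thm:model}
There are finitely many $\Gamma$-orbits of triples, and
\[
\Rep^\fo(G(F)_{\Omega'})\simeq\prod_{\ft\bmod\Gamma}\cU(\ft)^{\Gamma_\ft}.
\]
\end{theorem}

\begin{proof}
Define a category $\mathcal D$ as follows. An object is a pair $(\ff,\ft)$, where $\ft=(\theta,\fc,\tau)$ is a triple and $\ff$ is a $\tau$-stable facet of $\fH$ contained in $\overline\fc$. A morphism $(\ff,\ft)\to(\ff',\ft')$ is an element $\gamma\in\Gamma$ with $\gamma\ft=\ft'$ and $\ff'\subset\overline{\gamma\ff}$.

Let $I(\ff)$ be the set of walls of $\fc$ that contain $\ff$. Then $(\ff,\ft)\mapsto\TF(I(\ff),\tau)$ is a contravariant diagram on $\mathcal D$. We compute its limit in two ways.

\emph{First computation.} Let $\fc_\theta$ be the chamber of $\fH_\theta$ that contains $\fa$. Let $\mathcal D_0$ be the full subcategory of objects $(\ff_J,(\theta,\fc_\theta,\tau))$ with $\tau\in W_J\sigma$.

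The inclusion $\mathcal D_0\subset\mathcal D$ is an equivalence. Indeed, given $(\ff,\ft)$, choose an alcove of $\fH$ inside $\fc$ whose closure contains $\ff$, and move it to $\fa$ by $\Waff$. Then $\ff=\ff_J$ for some $J\subset\mathbb S$, and $\tau\sigma^{-1}\in\Waff$ maps $\sigma\ff_J$ to $\ff_J$. Both are facets of $\fa$, so $\sigma J=J$ and $\tau\in W_J\sigma$. This also shows that there are finitely many orbits of triples.

The objects of $\mathcal D_0$ over $J$ are exactly the objects of $\mathcal K_J$, and $I(\ff_J)=J_\theta$. An element $w\in W_J$ is $\theta$-positive if and only if $w\fc_\theta=\fc_{w\theta}$.

Let $\gamma$ be a morphism of $\mathcal D_0$ from an object over $J$ to one over $J'$. The alcove $\gamma\fa$ contains $\ff_{J'}$ in its closure. So $\gamma=w\omega$ for a unique $w\in W_{J'}$ and $\omega\in\Omega'$. Then $\omega J\subset J'$, and $w$ is a morphism of $\mathcal K_{J'}$. Thus $\mathcal D_0$ is the Grothendieck construction of $J\mapsto\mathcal K_J$ over the poset of the $J$, extended by $\Omega'$.

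Propositions~\ref{prop:endo} and~\ref{prop:finite}, with their naturality statements, now give
\[
\lim_{\mathcal D}\TF\simeq\Bigl(\lim_J\lim_{\mathcal K_J}\TF\Bigr)^{\Omega'}\simeq(\mathcal L^\fo)^{\Omega'}.
\]
By Theorem~\ref{thm:lanard} and Lemma~\ref{lem:rigid}, this is $\Rep^\fo(G(F)_{\Omega'})$.

\emph{Second computation.} Let $\mathcal P_\ft$ be the poset of $\tau$-stable facets of $\fH$ in $\overline\fc$. Then $\mathcal D$ is equivalent to the disjoint union of the categories $\mathcal P_\ft\rtimes\Gamma_\ft$, over the orbits of triples. On $\mathcal P_\ft$, the diagram is pulled back along the $\Gamma_\ft$-equivariant map $\ff\mapsto I(\ff)$.

Fix $I$. The poset $\{\ff\in\mathcal P_\ft: I\subset I(\ff)\}$ is the face poset of the decomposition of
\[
\Bigl(\overline\fc\cap\bigcap_{h\in I}h\Bigr)^\tau
\]
into the bounded polytopes $\ff^\tau$. This set is convex. It is non-empty, because $\tau$ has a fixed point and so acts on $\cA$ with finite order. So the poset is contractible.

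By Quillen's Theorem A, in the form \cite[Theorem 4.1.3.1]{Lur}, the map $\ff\mapsto I(\ff)$ is cofinal. Hence the limit over $\mathcal P_\ft$ is $\cU(\ft)$, and the theorem follows.
\end{proof}

Suppose that $\fo=\{1\}$. Then $\fH_\theta=\fH$, and every triple is $\Waff$-conjugate to $(1,\fa,\sigma)$. Writing $\cU_G=\cU(1,\fa,\sigma)$, we obtain
\begin{equation}\label{eq:unip}
\Rep^1(G(F)_{\Omega'})\simeq\cU_G^{\Omega'}.
\end{equation}

\subsection{The definition of $G_\ft$}

Fix a triple $\ft=(\theta,\fc,\tau)$. We attach a group to it by normalizing the root system as in \cite[\S4.3]{Oha}.

The arrangement $\fH_\theta$ is invariant under a lattice of translations. By \cite[VI, \S2.5]{Bou}, it is the arrangement of the affine Weyl group of a reduced root system $\Sigma$. Rescale each irreducible component of $\Sigma^\vee$ by the largest factor for which every $\alpha_h^\vee$, with $h\in\fH_\theta$, is an integer multiple of the coroot on its line. Comparing Cartan integers shows that these multiples are products of $2$'s and $3$'s.

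Put $Y_\ft=Y+\Z\Sigma^\vee$. The roots in $\Sigma$ are integer multiples of roots of the reductive quotients, so they are integral on $Y_\ft$. We obtain a root datum. If $G$ splits over $\breve F$, all the multiples are $1$, so that $\Sigma=\Phi_\theta$ and $Y_\ft=Y$.

The element $q^{-1}\tau$ acts on this root datum with finite order, and $\tau$ preserves the alcove $\fc$. Write the action on the alcove as $\omega\sigma_0$. Here $\sigma_0$ is an automorphism of the based root datum that fixes a special vertex, and $\omega$ is a length-zero element for the adjoint group. Let $G_\ft$ be the unramified quasi-split group defined by $\sigma_0$, twisted by a lift of $\omega$. Its Frobenius acts on $Y_\ft$ and on the alcove as $\tau$ does.

\begin{proof}[Proof of Theorem~\ref{thmB}]
Under either hypothesis, $Y_\ft\otimes\Z_\ell=Y\otimes\Z_\ell$, and the coroots of $G_\ft$ span the same $\Z_\ell$-lines as the $\alpha_h^\vee$. So $\cU(\ft)=\cU_{G_\ft}$. By \eqref{eq:unip} for $G_\ft$, this is $\Rep^1(G_\ft(F)^\circ)$. Now apply Theorem~\ref{thm:model} with $\Omega'=1$.
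\end{proof}

\subsection{On Dat's conjecture}

Assume (H), and let $\fo$ be the orbit attached to $\phi$. Fix a triple $\ft=(\theta,\fc,\tau)$ and put $H=G_\ft$.

Since the center of $G$ is connected, the stabilizer of $\theta$ in the finite Weyl group is the Weyl group of $\Phi_\theta$ \cite[Theorem 5.13]{DL}. So $H$ has dual group $Z_{\widehat G}(\phi)$. Moreover, the stabilizer of $\theta$ in $\widetilde W$ is the Iwahori--Weyl group of $H$. The stabilizer of $(\theta,\fc)$ is therefore $\Omega_H=\pi_1(H)$. Taking $\Omega'=\Omega^\sigma$, we find that $\Gamma_\ft=\Omega_H^\tau$.

The center of $H$ may be disconnected, so Lemma~\ref{lem:rigid} does not apply to $H$ directly. The next lemma deals with this.

\begin{lemma}\label{lem:H}
We have $\Rep^1(H(F))\simeq\cU(\ft)^{\Gamma_\ft}$.
\end{lemma}

\begin{proof}
Let $X$ be the dual of $Y$. We first show that $Y/\Z\Phi_\theta^\vee$ and $X/\Z\Phi_\theta$ have no $\ell$-torsion.

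By (H), this holds for $\Phi$ in place of $\Phi_\theta$. Hence it holds for the Levi subsystem $\Phi\cap\mathbb Q\Phi_\theta$. We may therefore assume that $\Phi$ is irreducible and that $\Phi_\theta$ has full rank. Then $\Phi_\theta^\vee$ arises by deleting a node $i$ from the extended Dynkin diagram of $\Phi^\vee$. The index $[\Z\Phi^\vee:\Z\Phi_\theta^\vee]$ is the label $n_i$. This is the order of $\theta$ on $\Z\Phi^\vee$, so it is prime to $\ell$. The index $[\Z\Phi:\Z\Phi_\theta]$ is the dual label, which divides $n_i$. This proves the assertion.

Let $m$ be the order of the torsion subgroup of $X/\Z\Phi_\theta$, and put $H'=H/Z(H)[m]$. Then $H'$ satisfies (H), and $f\colon H\to H'$ is a central isogeny of degree prime to $\ell$. Hence $\cU_{H'}=\cU(\ft)$. Applying \eqref{eq:unip} to $H'$ and to the subgroup $\Omega'=\Omega_H^\tau$ of $\Omega_{H'}^\tau$ gives
\[
\Rep^1(H'(F)_{\Omega'})\simeq\cU(\ft)^{\Gamma_\ft}.
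\]

It remains to show that $f^*\colon\Rep^1(H'(F)_{\Omega'})\to\Rep^1(H(F))$ is an equivalence. Both categories consist of $\Omega'$-equivariant objects in the corresponding categories $\mathcal L^1$, for actions that $f^*$ intertwines. So it suffices to treat the isogeny $\mathsf H\to\mathsf H'$ on each finite reductive quotient.

On rational points, its kernel is a central $\ell'$-group, which acts trivially on the unipotent blocks. Its image $\mathsf N$ is a normal subgroup with abelian $\ell'$-quotient $D$. Let $b$ be the unipotent idempotent of $\mathsf H'^{\tau}$. Its twists by the characters of $D$ belong to distinct central elements of the dual group, so they are orthogonal. Their sum is the unipotent idempotent $b'$ of $\mathsf N$. Therefore $x\mapsto xb$ is an isomorphism
\[
\cO[\mathsf N]b'\to\cO[\mathsf H'^\tau]b,
\]
with inverse $|D|$ times the projection to $\cO[\mathsf N]$.
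\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
By Theorem~\ref{thm:model} with $\Omega'=\Omega^\sigma$, and by Lemma~\ref{lem:H},
\[
\Rep^\phi(G(F))\simeq\prod_{\ft'\bmod\Gamma}\Rep^1(G_{\ft'}(F)).
\]
We have to identify the index set. Two triples that are conjugate under $\widetilde W$ are conjugate under $\Gamma$. Indeed, the conjugating element commutes with $\sigma$ modulo $\Waff$.

The group $\widetilde W$ acts transitively on the pairs $(\theta',\fc')$. So every triple is $\widetilde W$-conjugate to $(\theta,\fc,\omega\tau)$ for some $\omega\in\Omega_H$, whose class in the coinvariants $(\Omega_H)_\tau$ is well defined. Conversely, a class $\omega$ comes from a triple exactly when two conditions hold: $\omega$ maps to zero in $\Omega_\sigma$, and $\omega\tau$ has a fixed point in $\cA$.

Write $\cA$ as the product of the reduced apartment of $H$ and the space
\[
V=\bigl(X_*(Z(H))/X_*(Z(G))\bigr)\otimes\mathbb R .
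\]
On the first factor, $\omega\tau$ preserves an alcove and so has a fixed point. On the second, it has a fixed point if and only if $\omega$ vanishes in the coinvariants $V_\tau$. We also have
\[
(\Omega_H)_\tau\otimes\mathbb R=V_\tau\oplus(\Omega_\sigma\otimes\mathbb R).
\]
So the two conditions together say that $\omega$ is a torsion element of the kernel of $(\Omega_H)_\tau\to\Omega_\sigma$.

By Kottwitz's isomorphism \cite{Kot}, these elements form $\ker(H^1(F,H)\to H^1(F,G))$. By construction, the group attached to $(\theta,\fc,\omega\tau)$ is the twist of $H$ by the class of $\omega$.
\end{proof}

\subsection{On blocks of positive depth}

Suppose that $G$ splits over a tamely ramified extension, and that $p$ is odd and does not divide the order of the absolute Weyl group. Dat and Fintzen \cite{DF} prove that the category of smooth $\overline\Z[1/p]$-representations of $G(F)$ is a product of categories, each equivalent to the depth-zero category of a twisted Levi subgroup $G^0$.

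\begin{corollary}\label{cor:posdepth}
Under these assumptions, let $\Lambda$ be a $\Zl$-algebra.
\begin{enumerate}
\item Suppose that $\ell\geq5$. Then $\Rep_\Lambda(G(F))$ is a product of categories of the form
\[
\Bigl(\prod_\ft\Rep^1_\Lambda(G^0_\ft(F)^\circ)^{\Gamma_\ft}\Bigr)^{G^0(F)/G^0(F)^\circ},
\]
where each $G^0_\ft$ splits over an unramified extension.
\item Suppose that $G$ satisfies \textup{(H)}. Then each factor whose group $G^0$ splits over an unramified extension is a product of unipotent categories $\Rep^1_\Lambda(H(F))$.
\end{enumerate}
\end{corollary}

\begin{proof}
Representations of $G^0(F)$ are the equivariant objects among representations of $G^0(F)^\circ$. So (1) follows from Theorem~\ref{thmB}. A twisted Levi subgroup inherits the conditions in (H) on the center and on the fundamental group. So (2) follows from Theorem~\ref{thmA}.
\end{proof}

\subsection{On the dependence on $q$}

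The category $\cU_G^{\Omega^\sigma}$ in \eqref{eq:unip} is defined from the type of $G$ and the element $q\in\Z_\ell^\times$. Fix the type. For any $q\in\Z_\ell^\times$ of infinite order, let $\mathcal C_q$ be the subcategory of objects killed by $\ell^n$ in the corresponding category. We allow here the types of the groups $H$ in Theorem~\ref{thmA}.

\begin{proposition}\label{prop:const}
If $u\in\Z_\ell^\times$ is sufficiently close to $1$, then $\mathcal C_{qu}\simeq\mathcal C_q$.
\end{proposition}

\begin{proof}
Let $W$ be the finite Weyl group. The ring $R^W$ is local and Noetherian, with maximal ideal $\mathfrak n$, and it acts centrally on all the categories $\cB(I)$. Let $\mathfrak I_q\subset R^W$ be generated by $\ell^n$ and the elements $f-\sigma(f)$. By Lemma~\ref{lem:finite} and its proof, this ideal is open and kills every trace functor occurring in $\mathcal C_q$. Choose $m$ with $\mathfrak n^m\subset\mathfrak n\mathfrak I_q$.

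Multiplication by $u$ on $Y\otimes\Z_\ell$ gives an automorphism of $R$, which commutes with $W$, $\sigma$ and $\Omega$. For $u$ near $1$, it is the identity on $R^W/\mathfrak n^m$. Then $\mathfrak I_q\subset\mathfrak I_{qu}+\mathfrak n\mathfrak I_q$. By Nakayama's lemma, $\mathfrak I_{qu}\supset\mathfrak I_q\supset\mathfrak n^m$. So for both $q$ and $qu$, the trace functors in question are functors on the monoidal categories $\cB(I)/\mathfrak n^m$.

We may replace $\cB(I)$ by the strict monoidal category of words in the $B_s$, of which it is the additive idempotent completion. The automorphism $u$ acts on this category and fixes its objects. We claim that, modulo $\mathfrak n^m$, the morphisms are generated under composition, tensor products and $\cO$-linear combinations by finitely many of them.

Choose a finite sum $A_0$ of words, including the empty word, that contains every indecomposable object as a summand. For each $s$, choose maps that exhibit $A_0\otimes B_s$ as a summand of a sum of copies of $A_0$. By induction, every word is a summand of a sum of copies of $A_0$, through maps built from these. Together with generators of the finite-length $\cO$-module $\End(A_0)/\mathfrak n^m$, they generate. This proves the claim.

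By the Artin--Rees lemma, each generator is fixed modulo $\mathfrak n^m$ by an open subgroup of $\Z_\ell^\times$. There are finitely many $I$. So for $u$ near $1$, the automorphism $u$ is the identity on every $\cB(I)/\mathfrak n^m$. Hence $q$ and $qu$ define the same categories of trace functors, with the same restriction functors and the same action of $\Omega^\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Part (1) follows from \eqref{eq:unip} and Proposition~\ref{prop:const}.

For part (2), each $\Rep^\phi_\Lambda(G(F))$ is a product of a bounded number of categories $\mathcal C_q$, by Theorem~\ref{thm:model} and the proof of Theorem~\ref{thmA}. Only finitely many types occur. Indeed, $\Phi$ has finitely many subsystems, and a based root datum has finitely many conjugacy classes of automorphisms of finite order.

The set $\{q\in\Z_\ell^\times: v_\ell(q^{2(\ell-1)}-1)\leq a\}$ is compact and contains no root of unity. By Proposition~\ref{prop:const}, each type gives finitely many categories $\mathcal C_q$ as $q$ runs over this set.
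\end{proof}

\end{document}
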